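\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\C{\mathbf{C}}
\def\T{\mathbf{T}}
\def\A{\mathbb{A}}
\def\HH{\mathcal{H}}
\def\OL{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\Fbar{\overline{\F}_p}
\def\rhobar{\overline{\rho}}
\def\chibar{\overline{\chi}}
\def\Ybar{\overline{Y}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\Gal{\mathrm{Gal}}
\def\Frob{\mathrm{Frob}}
\def\Art{\mathrm{Art}}
\def\Ind{\mathrm{Ind}}
\def\End{\mathrm{End}}
\def\ad{\mathrm{ad}}
\def\ord{\mathrm{ord}}
\def\red{\mathrm{red}}
\def\diag{\mathrm{diag}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

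\begin{document}

\title{Modularity lifting in characteristic $p$ beyond CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We prove an unconditional modularity lifting theorem over a class of totally imaginary number fields which are not CM. The Galois representations have coefficients in a power series ring over a finite field. To be modular is to occur in the nearly ordinary cohomology of~$\PGL_2$ (see~\S\ref{ss:hida}). Here is a concrete case.

\begin{theorem}\label{thm:elliptic}
Let $E/\Q$ be a semistable elliptic curve of conductor~$N_E$, and let $p\ge 7$ be a prime of good ordinary reduction with $a_p\not\equiv\pm1 \bmod p$. Suppose that $\rhobar=\rhobar_{E,p}$ is surjective and is ramified at every prime dividing~$N_E$. Choose:
\begin{itemize}
\item a prime $d\equiv-1\bmod 4p$, not dividing $N_E$, such that $\rhobar(\Frob_d)^2$ has distinct eigenvalues;
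\item a prime element $a\equiv1\bmod p^2$ of $K=\Q(\zeta_p,\sqrt{-d})$, lying over a prime $\ell\nmid N_E$ which splits completely in~$K$, such that $\rhobar(\Frob_\ell)$ has distinct eigenvalues.
\end{itemize}
Then $F=K(a^{1/p})$ is not a CM field. Let $k/\F_p$ be finite, and let
$$\rho:G_F\to\SL_2(k[[t]])$$
be a continuous lift of $\rhobar|G_F$, unramified outside~$pN_E$, such that each $\rho|D_v$ with $v|p$ preserves a line lifting the connected part of~$E[p]$. Then $\rho$ is modular. Moreover, for suitable~$k$, there exist such~$\rho$ which do not extend to~$G_K$.
\end{theorem}

The Chebotarev density theorem supplies infinitely many choices of~$d$ and~$a$.

Calegari and Geraghty~\cite{CG} extended the Taylor--Wiles method to arbitrary number fields, subject to two conjectures. The first attaches Galois representations with the expected local properties to torsion classes, and the second confines those classes to a certain range of degrees. Calegari~\cite{Cal} proved a non-minimal ordinary lifting theorem over imaginary quadratic fields, assuming a form of the first conjecture. Khare and Thorne~\cite{KT} showed how to dispense with the second by localizing at a point of characteristic zero. Over CM fields, the work of Scholze~\cite{Sch} led to unconditional lifting theorems~\cite{ACC,AKT,CN}, and the modularity of all elliptic curves over imaginary quadratic fields has now been announced~\cite{OAI}. Quadratic extensions of totally real fields can be reached through $\mathrm{GSp}_4$~\cite{BCGP}. We know of no unconditional modularity lifting theorem in the literature over any other field.

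For the rest of the paper we work in the following setting.
\begin{quote}
$(\ast)$ The prime $p$ is at least $7$. The field $K$ is CM and Galois over~$\Q$, and it contains both $\zeta_p$ and an imaginary quadratic field in which $p$ splits. The field $F$ is obtained from~$K$ by a finite chain of cyclic extensions of degree~$p$, and every prime of $K$ above~$p$ splits completely in~$F$.
\end{quote}
The mod~$p$ cyclotomic character of such an $F$ is trivial. Theorem~\ref{thm:elliptic} is a consequence of our main result.

\begin{theorem}\label{thm:main}
Assume $(\ast)$. Let $\Sigma$ be a finite set of rational primes containing~$p$ and the primes which ramify in~$F$. Let
$$\rho:G_F\to\SL_2(k[[t]])$$
be continuous and unramified outside~$\Sigma$, with reduction~$\rhobar$. Suppose that:
\begin{enumerate}
\item The image of $\rhobar$ contains a conjugate of $\SL_2(\F_p)$.
\item If $v|p$, then $\rho|D_v\simeq\left(\begin{smallmatrix}\chi_v&*\\0&\chi_v^{-1}\end{smallmatrix}\right)$ with $\chibar_v^{\,2}\ne1$.
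\item If $v\nmid p$ lies above~$\Sigma$, then either $\rhobar|I_v$ is unipotent and non-trivial, or $\rhobar$ is unramified at~$v$ and $\rhobar(\Frob_v)$ has distinct eigenvalues.
\item The pair $(\rhobar,(\chibar_v)_{v|p})$ comes from a nearly ordinary cusp form of weight two on $\PGL_2/F$ which is unramified outside~$\Sigma$.
\end{enumerate}
Then $\rho$ is modular. More precisely, let $R$ be the $k$-algebra parametrizing such deformations of~$\rhobar$ \textup{(\S\ref{ss:def})}, and let $\T$ be the corresponding nearly ordinary Hecke algebra \textup{(\S\ref{ss:hida})}. Then
$$R^{\red}\simeq(\T/\varpi)^{\red},$$
and these rings have dimension at least $[F:\Q]/2$.
\end{theorem}

The main idea is to combine the patching method of~\cite{CG,KT} with Smith theory. Suppose that $F=K(a^{1/p})$. Multiplication by $a^{1/p}$ has order~$p$ in $\PGL_{np}(K)$, and the locally symmetric space of $\GL_n/F$ appears among its fixed points. Mod~$p$ eigenvalues therefore pass from $\GL_n/F$ to $\GL_{np}/K$, where~\cite{ACC} applies. This way of transferring eigenvalues goes back to Ash~\cite{Ash} and was developed in general by Treumann and Venkatesh~\cite{TV}. We separate the pieces of the resulting Galois representation by twisting, in the spirit of~\cite[\S V.3]{Sch}.

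Three difficulties stand between this transfer and a lifting theorem.

The first is local--global compatibility. We need to transfer the Hecke operators at~$p$, where the Brauer homomorphism of~\cite{TV} is not available. Instead, we compute a single matrix entry of an arbitrary Hecke operator acting on the fixed locus (Proposition~\ref{prop:smith}).

The second is that the transfer loses a nilpotent ideal, as happens in~\cite{Sch} and~\cite{Cal}. We bound the loss independently of the level, and then remove it by raising everything to a fixed $p$-power.

The third is that we have no Galois representations in characteristic zero, and no vanishing theorem in characteristic~$p$. We therefore patch integral complexes, and bound the dimension of their support in characteristic zero, where no Galois representation is needed. Only the special fibre is compared with a deformation ring.

\begin{remark}
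The theorem falls short of what one would really like in two respects. It does not prove the modularity of any representation in characteristic zero, in particular of any elliptic curve over~$F$, because Smith theory gives no information modulo~$p^2$. And hypothesis~(3) makes it a minimal lifting theorem: the known way to avoid Ihara's lemma, used in~\cite{ACC}, needs Galois representations in characteristic zero.
\end{remark}

\subsection{Notation}

We write $D_v$, $W_v$, $I_v$ for the decomposition, Weil and inertia groups at~$v$, and $\varpi_v$ for a uniformizer. Frobenius elements are geometric, and $\Art$ sends uniformizers to them. A place is said to lie in a set of rational primes if its residue characteristic does. Let $\A_F$ denote the finite adeles, and put
$$X=\prod_{v|\infty}\GL_n(\C)/\C^\times U(n),\qquad Y(U)=\GL_n(F)\backslash\bigl(X\times\GL_n(\A_F)/U\bigr).$$
All levels $U=\prod U_v$ are neat. Thus the stabilizer in $\GL_n(F)$ of a point $(x,gU)$ is the torsion-free group of scalars $F^\times\cap U$, and $Y(U)$ is a manifold.

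Let $\Sigma$ be a finite set of rational primes containing $p$ and the primes ramified in~$F$. Let $Q\subset\Sigma-\{p\}$ consist of primes which split completely in~$F$, and write $P=Q\cup\{p\}$. Let $J_v(c)\subset\GL_n(\OL_{F,v})$ be the group of matrices which are upper triangular unipotent modulo~$\varpi_v^c$. We say that $U$ has \emph{type $(\Sigma,Q)$} if
$$U_v=\GL_n(\OL_{F,v})\ \ (v\notin\Sigma),\qquad U_v=J_v(1)\ \ (v\in Q),\qquad U_v=J_v(c)\ \ (v|p)$$
for some $c\ge1$.

\subsection{Hecke operators}

For $w\notin\Sigma$, let $T_{w,i}$ be the double coset of $\diag(\varpi_w,\dots,\varpi_w,1,\dots,1)$, with $\varpi_w$ repeated $i$ times, and write $T_w=T_{w,1}$. Since $N(w)\equiv1\bmod p$, the Hecke polynomial in characteristic~$p$ is
$$P_w(Z)=\sum_{i=0}^n(-1)^iT_{w,i}Z^{n-i}.$$
For $v\in P$, let $M_v$ be the monoid of diagonal matrices whose entries have non-increasing valuations. The map $\mu\mapsto[U_v\mu U_v]$ is multiplicative on~$M_v$. Let $\HH$ be the tensor product over~$\Fbar$ of the spherical Hecke algebras outside~$\Sigma$ and the monoid algebras $\Fbar[M_v]$.

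The \emph{ordinary part} $H^*(Y(U),\Fbar)^{\ord}$ is the largest summand on which all the $M_v$ act invertibly. Let $A(U)$ be the image of~$\HH$ in its endomorphism ring. The action of $M_v$ on the ordinary part extends to the diagonal torus, and we define characters
$$\chi_{v,i}:W_v\to A(U)^\times,\qquad\chi_{v,i}(\Art(x))=\diag(1,\dots,x,\dots,1),$$
with $x$ in the $i$th position.

If $A$ is an $\F_p$-algebra and $e$ is a power of~$p$, we write
$$A/I_e,\qquad I_e=\{x\in A: x^e=0\}.$$
The map $x\mapsto x^e$ is an injective ring homomorphism $A/I_e\to A$.

\subsection{The nearly ordinary Hecke algebra}\label{ss:hida}

Take $n=2$, and let $\Ybar(U)=Y(U)/\A_F^\times$ be the corresponding manifold for~$\PGL_2$. Let $\OL$ be the ring of integers in a sufficiently large finite extension of~$\Q_p$, with uniformizer~$\varpi$ and residue field~$k$. Fix the level away from~$p$, and let $U(c)$ have level $J_v(c)$ at all $v|p$. Fix a large integer~$c_0$, and put
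$$D=\prod_{v|p}(1+\varpi_v^{c_0}\OL_{F,v})\simeq\Z_p^{[F:\Q]},\qquad\Lambda=\OL[[D]].$$
Hecke operators act on homology by transposition, and $x\in D$ acts as $\diag(x,1)$. By Hida's theory (\cite{Hida}, \cite[\S6]{KT}), the module
$$\varprojlim_cH_*(\Ybar(U(c)),\OL)^{\ord}$$
is the homology of a perfect complex of $\Lambda$-modules. The nearly ordinary Hecke algebra is the finite $\Lambda$-algebra generated by the $T_w$ and the~$M_v$ acting on this module.

A representation $\rho$ as in Theorem~\ref{thm:main} is \emph{modular} if, for some tame level, there is a continuous map from this algebra to $k[[t]]$ with
$$T_w\mapsto\tr\rho(\Frob_w)\ \text{ for almost all } w,\qquad\diag(x,1)\mapsto\chi_v(\Art(x))\ \text{ for } v|p.$$
Hypothesis~(4) means that the same formulas for $(\rhobar,\chibar_v)$ define a maximal ideal~$\m$, and that the eigenvalues of a cusp form as in~(4) reduce to~$\m$. In particular,
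\begin{equation}\label{eq:seed}
H_*(\Ybar(U(c_0)),\OL)^{\ord}_\m[1/p]\ne0
\end{equation}
for a suitable tame level and~$c_0$. We write $\T$ for the localization of the Hecke algebra at~$\m$.

\section{Galois representations}

Call $\rhobar:G_F\to\GL_n(\Fbar)$ \emph{generic} if it is irreducible and there is a prime $\ell\ne p$, split completely in~$F$, such that $\rhobar$ is unramified at every $w|\ell$ and $\rhobar(\Frob_w)$ has distinct eigenvalues. A maximal ideal $\m$ of $A(U)$ is \emph{associated} to~$\rhobar$ if, for all $w\notin\Sigma$, the representation $\rhobar$ is unramified at $w$ and $P_w\bmod\m$ is the characteristic polynomial of $\rhobar(\Frob_w)$.

\begin{theorem}\label{thm:galois}
Assume $(\ast)$. There is a power $e$ of~$p$, depending only on $F$ and~$n$, with the following property. Let $U$ have type $(\Sigma,Q)$, let $\m\subset A(U)$ be associated to a generic~$\rhobar$, and put $A=A(U)_\m/I_e$. Then $\rhobar$ has a continuous lift $\rho_A:G_F\to\GL_n(A)$ such that:
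\begin{enumerate}
\item If $w\notin\Sigma$, then $\rho_A$ is unramified at~$w$, and $\rho_A(\Frob_w)$ has characteristic polynomial~$P_w$.
\item If $v\in P$ and $g\in W_v$, then $\det(Z-\rho_A(g))=\prod_i(Z-\chi_{v,i}(g))$.
\item If $v|p$ and $g_1,\dots,g_n\in W_v$, then
$$(\rho_A(g_1)-\chi_{v,1}(g_1))\cdots(\rho_A(g_n)-\chi_{v,n}(g_n))=0.$$
\end{enumerate}
\end{theorem}

We only use the case $n=2$, but the proof is an induction on $[F:K]$ which involves all~$n$. The parts which matter for patching are (2), (3), and the independence of~$e$ from $\Sigma$, $Q$ and~$U$.

\subsection{Changing the space}

Until the end of~\S\ref{s:proof}, cohomology has coefficients in~$\Fbar$.

\begin{lemma}\label{lem:descent}
Let a compact Lie group $\Theta$ (possibly finite) act on a manifold~$Y$. Let $f$ be a linear combination of $\Theta$-equivariant finite covering correspondences on~$Y$. If $f$ kills $H^*(Y)$, then $f^{\dim Y+1}$ kills $H^*_\Theta(Y)$. If $\Theta$ acts freely, it therefore kills $H^*(Y/\Theta)$.
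\end{lemma}

\begin{proof}
The operator $f$ acts on the spectral sequence $H^i(B\Theta,H^j(Y))\Rightarrow H_\Theta^{i+j}(Y)$, which has at most $\dim Y+1$ non-zero rows.
\end{proof}

We apply this to normal coverings of locally symmetric spaces, and to torus bundles obtained by dividing by a larger part of the centre at infinity. The exponent does not depend on the level in either case.

\subsection{The CM case}\label{ss:CM}

Suppose that $F=K$. We use two results of~\cite{ACC}. Both concern the integral derived Hecke algebra of $\GL_n/K$ at a non-Eisenstein maximal ideal, and both hold modulo an ideal whose degree of nilpotence depends only on $n$ and $[K:\Q]$.

Theorem~3.1.1 of~\cite{ACC} gives a representation satisfying~(1), and satisfying~(2) at places $v\nmid p$ of level~$J_v(1)$ whose residue characteristic splits in an imaginary quadratic subfield of~$K$. Theorem~5.5.1 of~\cite{ACC} gives a representation on the ordinary part which satisfies~(1), and satisfies (2) and~(3) at $v|p$. It requires that $[K:\Q]>2$, that $p$ split in an imaginary quadratic subfield, and that $\rhobar$ be decomposed generic. The formulas in~\cite{ACC} contain powers of $N(v)$ for $v\nmid p$ and of the cyclotomic character, all of which are trivial modulo~$p$.

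The hypotheses hold here. A prime which splits completely in~$K$ is $1\bmod p$, so generic representations are decomposed generic. The condition imposed in~\cite{ACC} on the set of bad places holds because ours consists of all places above a set of rational primes containing those ramified in~$K$. The space used in~\cite{ACC} is a principal torus bundle over~$Y(U)$. By Lemma~\ref{lem:descent}, both representations may thus be pushed forward to~$A$ for a suitable~$e$. They have the same traces by~(1), so they are conjugate~\cite{Car}. This proves Theorem~\ref{thm:galois} for~$K$.

\section{Smith theory}

Let $F/F'$ be the last step in the chain of~$(\ast)$. Write $F=F'(\gamma)$ with $\gamma^p=a\in F'$. Let $G\simeq\GL_{np}$ be the automorphism group of $F^n$ as an $F'$-vector space. We regard $\gamma$ as an element of $G(F')$. Its centralizer is $H=\mathrm{Res}_{F/F'}\GL_n$. In this section $X$ is the symmetric space of~$G$, and $\A=\A_{F'}$.

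Let $U'\subset G(\A)$ be neat and normalized by~$\gamma$, and put $U_H=U'\cap H(\A)$. The formula
$$\sigma(x,gU')=(\gamma x,\gamma g\gamma^{-1}U')$$
defines an action of $\Z/p$ on $Y=Y(U')$. The fixed locus $X^\gamma$ consists of the Hermitian forms, up to scaling, for which the eigenspaces of~$\gamma$ are orthogonal. Hence
$$Y_H=H(F')\backslash\bigl(X^\gamma\times H(\A)/U_H\bigr)$$
is a principal torus bundle over the space $Y(U_H)$ for $\GL_n/F$.

\begin{prop}\label{prop:smith}
Let $f$ be an $\Fbar$-linear combination of characteristic functions of double cosets of~$U'$, each stable under conjugation by~$\gamma$. If $f$ kills $H^*_{\Z/p}(Y)$, then the restriction of the function $f$ to $H(\A)$ kills $H^*(Y_H)$.
\end{prop}

\begin{proof}
We begin with an observation. Let $z,z'\in X\times G(\A)/U'$ be fixed by~$\sigma$, and suppose that $\delta z=z'$ with $\delta\in G(F')$. Then $\gamma\delta\gamma^{-1}$ also sends $z$ to~$z'$. So the commutator $\delta^{-1}\gamma\delta\gamma^{-1}$ is a scalar in~$U'$. It has determinant one, and so is trivial by neatness. Thus
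\begin{equation}\label{eq:delta}
\delta\in H(F').
\end{equation}
It follows that $Y_H\to Y^\sigma$ is injective. Its image is a union of connected components, because a path in $Y^\sigma$ starting on~$Y_H$ lifts to a path in~$X^\gamma$.

Fix a $\gamma$-stable double coset~$C$, and consider its correspondence
$$Y_C=G(F')\backslash\{(x,gU',g'U'):g^{-1}g'\in C\},\qquad \pi_1,\pi_2:Y_C\to Y.$$
The Hecke operator is $\pi_{1*}\pi_2^*$. For $j>\dim Y$, the localization theorem of Smith theory gives
$$H^j_{\Z/p}(Y)\xrightarrow{\ \sim\ }H^j_{\Z/p}(Y^\sigma)=\bigoplus_iH^i(Y^\sigma)\otimes H^{j-i}(\Z/p)\simeq H^*(Y^\sigma).$$
The covering $\pi_1^{-1}(Y^\sigma)$ of~$Y^\sigma$ is the disjoint union of $Y_C^\sigma$ and a part on which $\sigma$ acts freely. The latter has no equivariant cohomology in degree~$j$. So the operator induced on $H^*(Y^\sigma)$ is given by the correspondence~$Y_C^\sigma$.

Now $H^*(Y_H)$ is a direct summand of $H^*(Y^\sigma)$. We compute the matrix entry of this operator from $H^*(Y_H)$ to itself. The points of $Y_C^\sigma$ above $(x,hU')\in Y_H$ are the $\sigma$-fixed cosets $g'U'\subset hC$. By~\eqref{eq:delta}, the image of $(x,g'U')$ lies on~$Y_H$ exactly when $g'\in H(\A)U'$. These cosets correspond bijectively to the cosets of~$U_H$ in $h(C\cap H(\A))$. The matrix entry is therefore the Hecke operator of $C\cap H(\A)$.

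By linearity, the matrix entry of~$f$ is $f|H(\A)$. It vanishes if $f$ acts as zero.
\end{proof}

We do not claim that $H^*(Y_H)$ is a Hecke-stable summand, nor that restriction to $H(\A)$ is multiplicative on the full Hecke algebra at~$p$. Neither will be needed.

For a finite order Hecke character $\psi$ of~$F$ with values in $\Fbar^\times$, put $P_w^\psi(Z)=\psi(\varpi_w)^nP_w(Z/\psi(\varpi_w))$. We also regard $\psi$ as a character of~$G_F$.

\begin{prop}\label{prop:transfer}
There is a power $e$ of~$p$, depending only on $F$ and~$n$, with the following property. Let $U\subset\GL_n(\A_F)$ have type $(\Sigma,Q)$, and let $\psi$ be unramified at~$P$. Let $\Sigma'\supsetneq\Sigma$ be finite, and suppose that $\psi$ is unramified and $a$ is a unit outside~$\Sigma'$. Then there are a level $U'$ of type $(\Sigma',Q)$ for $\GL_{np}/F'$ and a homomorphism
$$\beta:A(U')\to A(U)/I_e$$
such that:
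\begin{enumerate}
\item If $v\notin\Sigma'$, then $\beta(P_v(Z))=\prod_{w|v}P_w^\psi(Z^{[F_w:F'_v]})$.
\item If $v\in P$, and $w_1,\dots,w_p$ are the places of~$F$ above it, then
$$\beta\circ\chi_{v,(j-1)n+i}=\chi_{w_j,i}\cdot\psi|W_{w_j}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose local bases of the lattice $\OL_F^n$ over $\OL_{F'}$. At $v\in P$, choose them so that $H$ is block diagonal, with blocks ordered as $w_1,\dots,w_p$. This determines $U'_v$ for $v\in P$ and for $v\notin\Sigma'$, and these groups are normalized by~$\gamma$. At the remaining places, $\gamma$ and $\prod_{w|v}U_w$ generate a group which is compact modulo the centre. It therefore normalizes arbitrarily small compact open subgroups~$U'_v$. Take these so small that $U'$ is neat, $U_H\subset U$, and $\psi\circ\det$ is trivial on~$U_H$. Then $U_H$ is normal in~$U$.

Let $\HH'$ be the abstract Hecke algebra for $G$ of type $(\Sigma',Q)$. Its double cosets are $\gamma$-stable. We claim that restriction to $H(\A)$ is a homomorphism on~$\HH'$.

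For $v\in P$ and $\mu\in M_v$, the Iwahori decomposition gives
$$U'_v\mu U'_v\cap H(F'_v)=U_{H,v}\mu U_{H,v}.$$
So restriction is induced by an inclusion of monoids. For $v\notin\Sigma'$, we have $\OL_F\otimes\OL_{F',v}=\OL_{F',v}[\gamma]$, so the lattices fixed by~$\gamma$ are exactly the $\OL_F$-lattices. In the sum defining a convolution at an element of $H(F'_v)$, the other lattices fall into orbits of size~$p$, which contribute zero. (This is the Brauer homomorphism of~\cite{TV}.) The claim follows.

The operator $T_{v,i}$ is the sum over sublattices whose quotient is a vector space of dimension~$i$ over the residue field. Keeping only the $\OL_F$-sublattices shows that $P_v(Z)$ restricts to $\prod_{w|v}P_w(Z^{[F_w:F'_v]})$.

Let $\beta(f)=(\psi\circ\det)\cdot f|H(\A)$. This is a homomorphism on~$\HH'$, and it satisfies (1) and~(2). Suppose that $f$ kills $H^*(Y(U'))$. By Lemma~\ref{lem:descent} and Proposition~\ref{prop:smith}, a bounded power of $f|H(\A)$ kills $H^*(Y_H)$, and so a bounded power kills $H^*(Y(U_H))$. Multiplication by the locally constant function $\psi\circ\det$ conjugates $f|H(\A)$ into $\beta(f)$. One more application of Lemma~\ref{lem:descent} shows that $\beta(f)^e$ kills $H^*(Y(U))$, where $e$ depends only on the dimensions of the spaces involved.

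Finally, suppose only that $f$ kills the ordinary part. Then $\mu f$ kills all of $H^*(Y(U'))$ for some $\mu\in\prod_vM_v$. Since $\beta(\mu)$ is a unit in $A(U)$, we again have $\beta(f)^e=0$ in $A(U)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:galois}}\label{s:proof}

By~\S\ref{ss:CM} and induction, we may assume the theorem for $\GL_{np}/F'$. Let $e$ be the product of the exponent in that theorem and the one in Proposition~\ref{prop:transfer}. Let $\ell$ be a prime as in the definition of genericity of~$\rhobar$.

Call a character $\psi$ \emph{suitable} if it has the following properties.
\begin{enumerate}
\item[(a)] Its order is a prime $m\ne p$ which divides neither the order of the image of~$\rhobar$ nor the order of any of the characters $\chi_{w,i}\bmod\m$.
\item[(b)] If $v$ is a place of~$F'$ in $P\cup\{\ell\}$, then $\psi$ is unramified at all $w|v$, and the values $\psi(\varpi_w)$ are distinct.
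\item[(c)] There is a place $v\notin\Sigma$ of~$F'$, split in~$F$, such that $\psi$ is ramified at exactly one place above~$v$.
\end{enumerate}
By the Grunwald--Wang theorem, suitable characters exist for every large~$m$. We may also require that (b) hold at any one further place split in~$F$, and that $\psi$ be unramified above any given rational prime.

\subsection{The induced representation}

Let $\psi$ be suitable. By~(c), the $p$ conjugates of $\rhobar\otimes\psi$ under $\Gal(F/F')$ are pairwise non-isomorphic, so $\overline r=\Ind_F^{F'}(\rhobar\otimes\psi)$ is irreducible. By (a) and~(b), it is generic. The pullback of~$\m$ under~$\beta$ is associated to~$\overline r$. We therefore obtain a lift
$$r:G_{F'}\to\GL_{np}(A)$$
of~$\overline r$, satisfying the images under~$\beta$ of the identities in Theorem~\ref{thm:galois}.

\begin{lemma}
We have $r\simeq\Ind_F^{F'}(\rho_\psi\otimes\psi)$ for a lift $\rho_\psi:G_F\to\GL_n(A)$ of~$\rhobar$.
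\end{lemma}

\begin{proof}
At an inert place, $\beta(P_v)$ is a polynomial in~$Z^p$. By Chebotarev, $\tr r$ vanishes outside~$G_F$. Choose $s\in G_{F'}-G_F$, and for $i\in\Z/p$ let $B_i$ be the $A$-span of $r(s^iG_F)$. By Nakayama's lemma, $\sum B_i=M_{np}(A)$. Also $\tr(B_iB_j)=0$ unless $i+j=0$. Since the trace pairing is perfect, the sum is direct.

Thus $B_0$ is a free $A$-module, and its reduction is the span of $\overline r(G_F)$, which is $M_n(\Fbar)^p$. Lifting matrix units gives $B_0\simeq M_n(A)^p$. Conjugation by $r(s)$ permutes the factors cyclically, and the lemma follows.
\end{proof}

\subsection{Places outside $\Sigma$}

Let $w\notin\Sigma'$ lie above~$v$. If $v$ is inert, then
$$\det(Z^p-(\rho_\psi\otimes\psi)(\Frob_w))=P_w^\psi(Z^p),$$
and so $\rho_\psi$ satisfies~(1) at~$w$. If $v$ splits, then
$$\prod_{w|v}\det(Z-(\rho_\psi\otimes\psi)(\Frob_w))=\prod_{w|v}P_w^\psi(Z),$$
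and the two factorizations agree modulo~$\m$. Suppose that the values $\psi(\varpi_w)$ for $w|v$ are distinct. Then the factors are pairwise coprime modulo~$\m$, by~(a). Hensel's lemma shows that the factorizations agree, so again (1) holds at~$w$.

Next we show that $\rho_\psi$ is independent of all choices. Let $\psi,\psi'$ be suitable, of orders $m\ne m'$. (The Kummer generators and the sets~$\Sigma'$ used for them may differ.) By~(c), the conjugates of $\psi$ and~$\psi'$ define a surjection $G_F\to\mu_m^p\times\mu_{m'}^p$. The image of $\rho_\psi\times\rho_{\psi'}$ has order prime to~$mm'$, so the kernel of $\rho_\psi\times\rho_{\psi'}$ still surjects onto $\mu_m^p\times\mu_{m'}^p$. Hence each element of this image is a Frobenius element at a split place to which the previous paragraph applies for both characters. So $\rho_\psi$ and $\rho_{\psi'}$ have the same trace, and they are conjugate~\cite{Car}. If $m=m'$, compare both with a third character. Call the common representation~$\rho_A$.

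Given any $w\notin\Sigma$, we may choose $a$ and~$\psi$ so that $w\notin\Sigma'$, and so that the values of $\psi$ at the conjugates of $w$ are distinct. This proves~(1).

\subsection{Places in $P$}

Let $v\in P$ be a place of~$F'$, and identify $W_w$ with $W_v$ for each $w|v$. Then
$$r|W_v=\bigoplus_{w|v}(\rho_A\otimes\psi)|W_w.$$
Suppose that $g\in W_v$ has valuation prime to~$m$. By (a) and~(b), the same application of Hensel's lemma turns identity~(2) for $r(g)$ into identity~(2) for $\rho_A(g)$ at each~$w$. The representations $\rho_A|W_w$ and $\chi_{w,i}$ have finite image of order prime to~$m$. So every element of $W_w$ has the same image under them as some element of valuation prime to~$m$. This proves~(2).

For~(3), restrict the corresponding identity for~$r$ to the summand indexed by $w=w_j$. For every index outside $(j-1)n+1,\dots,jn$, take the argument to be a Frobenius lift. By (a) and~(b), the resulting factors are invertible on this summand. They all stand to the left or to the right of the remaining $n$ factors, and so they may be cancelled. What remains is~(3) for~$\rho_A$. \qed

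\section{The argument}

We now prove Theorem~\ref{thm:main}. Enlarge $k$ so that it contains the eigenvalues of all elements in the image of~$\rhobar$. Put $\ell_0=[F:\Q]/2$, and let $\ad^0$ be the trace zero adjoint representation of~$\rhobar$. It is isomorphic to its Tate dual.

\subsection{Taylor--Wiles primes}

Theorem~\ref{thm:galois} treats all places above a rational prime together, so we use the following variant of the usual lemma.

\begin{lemma}\label{lem:TW}
Let $N\ge1$. There are infinitely many primes $\ell\equiv1\bmod p^N$, split completely in~$F$, such that $\rhobar(\Frob_w)$ has distinct eigenvalues for all $w|\ell$. Given a non-zero class $\kappa\in H^1(F,\ad^0)$, we may also require that $\kappa|D_w\ne0$ for some $w|\ell$.
\end{lemma}

\begin{proof}
By Dickson's theorem, the projective image of~$\rhobar$ is $\PSL_2(k')$ or $\PGL_2(k')$ for a finite field~$k'$. The Galois closure $\widetilde F$ of~$F$ over~$\Q$ is a $p$-extension of~$K$, so the projective image of $G_{\widetilde F}$ still contains $\PSL_2(k')$.

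Let $L$ be the Galois closure over~$\Q$ of $F(\ad^0,\zeta_{p^N})$, and let $\Xi$ be the commutator subgroup of $\Gal(L/\widetilde F)$. It is a subdirect product of copies of the simple group $\PSL_2(k')$. Hence it is a direct product of such copies, and each $G_\Q$-conjugate of the projective representation factors through one of them. Choose $g\in G_{\widetilde F}$ mapping to an element of~$\Xi$ all of whose components have order two. Then $g$ fixes $\zeta_{p^N}$, and every $G_\Q$-conjugate of~$g$ has distinct eigenvalues under~$\rhobar$.

We have $H^0(\Xi,\ad^0)=0$. Also $H^1(\Xi,\ad^0)=0$, by \cite[Lemma~2.48]{DDT} and the perfectness of the other factors. Since $\Xi$ is normal in $\Gal(L/F)$, it follows that $\kappa|G_L\ne0$. As $\ad^0$ is irreducible, $\kappa(G_L)$ spans it. After multiplying $g$ by an element of~$G_L$, we may thus assume that $\kappa(g)\notin(g-1)\ad^0$. Now apply Chebotarev.
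\end{proof}

In particular, $\rhobar$ is generic. We add one prime from the lemma to~$\Sigma$, which preserves hypothesis~(3), and use it to make the tame level neat. From now on $\Sigma$ is fixed, $Q$ denotes a finite set of primes from the lemma which is disjoint from~$\Sigma$, and our levels have type $(\Sigma\cup Q,Q)$.

\subsection{Deformation rings}\label{ss:def}

Let $R_Q$ be the complete local $k$-algebra which represents deformations of~$\rhobar$ with determinant one, unramified outside $\Sigma\cup Q$, such that:
\begin{enumerate}
\item[(i)] If $v|p$, then $D_v$ preserves a line, and acts on it by a lift of~$\chibar_v$ which is trivial on $\Art(\mu_{p^\infty}(F_v))$.
\item[(ii)] If $v\in\Sigma$ does not divide~$p$, then the restriction to~$I_v$ is conjugate to the constant deformation.
\end{enumerate}
Put $R=R_\emptyset$.

\begin{lemma}\label{lem:local}
There is a power $e$ of~$p$, depending only on $F$ and~$\Sigma$, with the following property. Let $A$ be a complete Noetherian local $k$-algebra with residue field $k$. Let $\rho_A$ be a lift of~$\rhobar$ to $\SL_2(A)$ such that each $D_v$ with $v|p$ acts on some line by a lift of~$\chibar_v$. Then the reduction of $\rho_A$ to $A/I_e$ satisfies \textup{(i)} and~\textup{(ii)}.
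\end{lemma}

\begin{proof}
A unit of $A$ of order dividing~$e$ is trivial in $A/I_e$. This gives~(i). It also gives~(ii) when $\rhobar$ is unramified at~$v$. Indeed, in that case $\rho_A|D_v$ is a sum of two characters \cite[Lemma~2.44]{DDT}, whose orders on inertia divide the $p$-part of $N(v)-1$.

Suppose instead that $\rhobar|I_v$ is unipotent and non-trivial. Then $I_v$ acts through its maximal pro-$p$ quotient, with generator~$\tau$, say. The matrix $x=\rho_A(\tau)$ is conjugate to~$x^q$, where $q=N(v)\equiv1\bmod p$. By Cayley--Hamilton,
$$(x^q-x)(x^q-x^{-1})=0.$$
If $p^b$ exactly divides $q-1$, this says that $(x-1)^{p^b+1}=0$. Since $(x-1)^2=(\tr x-2)x$, the element $\tr x-2$ lies in~$I_e$ when $e>p^b$. A matrix of trace two and determinant one with non-scalar reduction is conjugate to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and (ii) follows.
\end{proof}

Since $k[[t]]$ is reduced, the representation~$\rho$ of Theorem~\ref{thm:main} defines a point of~$R$.

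\begin{lemma}\label{lem:count}
There is an integer $h$ such that, for every $N$, there is a set $Q_N$ of primes from Lemma~\ref{lem:TW} with exactly $h$ places of~$F$ above it, for which $R_{Q_N}$ is a quotient of
$$R_\infty=k[[x_1,\dots,x_{\ell_0+h}]].$$
\end{lemma}

\begin{proof}
The tangent space of~$R_Q$ is a Selmer group with local conditions $L_v\subset H^1(F_v,\ad^0)$. We compute $\dim L_v-\dim H^0(F_v,\ad^0)$ at each place. At places of type~(ii), $L_v$ is the unramified subspace, and we get~$0$. At places in~$Q$ there is no condition, and we get $\dim H^2(F_v,\ad^0)=1$. Each of the $\ell_0$ complex places gives~$-3$.

For $v|p$, let $\mathfrak n\subset\mathfrak b\subset\ad^0$ be the subalgebras determined by the line. Since $\chibar_v^{\,2}\ne1$, we have
$$H^0(F_v,\mathfrak n)=H^2(F_v,\mathfrak n)=H^0(F_v,\ad^0/\mathfrak b)=0.$$
So $H^1(F_v,\mathfrak b)$ injects into $H^1(F_v,\ad^0)$ and surjects onto $\mathrm{Hom}(F_v^\times,k)$, and $H^2(F_v,\mathfrak b)$ has dimension one. The condition on roots of unity has codimension one. The local Euler characteristic formula now gives $2[F_v:\Q_p]$.

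Thus the dimension of the Selmer group exceeds that of the dual Selmer group by $2[F:\Q]-3\ell_0+h=\ell_0+h$. By Lemma~\ref{lem:TW}, the dual Selmer group can be killed using a number of primes which is independent of~$N$.
\end{proof}

\subsection{Patched complexes}

Choose an eigenvalue $\alpha_w$ of $\rhobar(\Frob_w)$ at each $w\in Q_N$, and a quotient $\Z/p^N$ of the multiplicative group of the residue field at~$w$. Put
$$\Lambda_N=\OL[D/D^{p^N}],\qquad S_N=\Lambda_N[(\Z/p^N)^h],\qquad S_\infty=\Lambda[[\Z_p^h]].$$
Let $\delta_1,\dots,\delta_h$ be the generators of $\Z_p^h$.

We use the standard complexes of the Taylor--Wiles--Hida tower (\cite[\S9]{CG}, \cite[\S\S5--6]{KT}). Their construction works over any number field and uses no Galois representation other than~$\rhobar$. Let $C^0$ be the perfect complex of $\Lambda$-modules of~\S\ref{ss:hida}, localized at~$\m$. Consider the cover with group $D/D^{p^N}\times(\Z/p^N)^h$ of the $\PGL_2$-space with Iwahori level at~$Q_N$ and sufficiently deep Iwahori level at~$p$. Take the ordinary part of its chain complex, and localize at~$\m$ and at the elements $\diag(\varpi_w,1)-\alpha_w$. The result is a perfect complex $C_N$ of $S_N$-modules, with a Hecke-equivariant isomorphism
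$$C_N\otimes^{\mathbf L}_{S_N}\Lambda_N\simeq C^0\otimes^{\mathbf L}_\Lambda\Lambda_N.$$
The ranks of a minimal representative of $C_N$ are therefore independent of~$N$. A bar will denote derived reduction modulo~$\varpi$.

Let $A_N\subset\End_{D(\overline S_N)}(\overline C_N)$ be the commutative algebra generated by the Hecke operators. It contains the diamond operators. The kernel of its action on homology is nilpotent of bounded order. The spaces used to define $C_N$ have normal coverings by spaces $Y(U)$ of type $(\Sigma\cup Q_N,Q_N)$. So by Lemma~\ref{lem:descent} and Theorem~\ref{thm:galois}, there is a lift $\rho_N$ of~$\rhobar$ to $A_N/I_e$, with $e$ independent of~$N$. (It descends from $\Fbar$ to~$k$ by~\cite{Car}.) Its determinant is one, because the centre acts trivially.

At $v|p$, the characters $\chi_{v,1},\chi_{v,2}$ are distinct modulo~$\m$. Choose $g_0\in W_v$ on which their reductions differ. The image of $\rho_N(g_0)-\chi_{v,2}(g_0)$ is then a line, and by Theorem~\ref{thm:galois}(3), $W_v$ acts on it by $\chi_{v,1}$. After increasing~$e$, Lemma~\ref{lem:local} gives a homomorphism
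$$R_{Q_N}\to A_N/I_e.$$
It is surjective. Its image contains the~$T_w$, and it contains the $\chi_{v,i}(g_0)$ by Hensel's lemma. It then contains every
$$\chi_{v,1}(g)=\frac{\tr\rho_N(gg_0)-\chi_{v,2}(g_0)\tr\rho_N(g)}{\chi_{v,1}(g_0)-\chi_{v,2}(g_0)},$$
and the same argument applies at the places in~$Q_N$.

Take $e$ to be a power of~$|k|$. Composing with $x\mapsto x^e$, we obtain $k$-algebra homomorphisms
$$\phi_N:R_\infty\twoheadrightarrow R_{Q_N}\to A_N$$
whose image is the subring of $e$th powers. They send the universal trace of $\Frob_w$ to~$T_w^e$. Let $\overline\T\subset\End_{D(\overline\Lambda)}(\overline C{}^0)$ be the $\overline\Lambda$-algebra generated by the Hecke operators. The same construction with $Q$ empty gives, in the limit over~$N$, a homomorphism
$$\phi:R\to\overline\T$$
with the same two properties.

Now patch, using an ultrafilter or the usual diagonal argument. We obtain:
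\begin{enumerate}
\item A perfect complex $C_\infty$ of $S_\infty$-modules with $C_\infty\otimes^{\mathbf L}_{S_\infty}\Lambda\simeq C^0$.
\item A commutative local $\overline S_\infty$-subalgebra $A_\infty\subset\End_{D(\overline S_\infty)}(\overline C_\infty)$, finite over $\overline S_\infty$.
\item A homomorphism $\phi_\infty:R_\infty\to A_\infty$ onto the subring of $e$th powers.
\item A surjection $R_\infty\to R$, such that the action of $R_\infty$ on $\overline C{}^0$ induced by $\phi_\infty$ is the action through~$\phi$.
\item Elements $z_1,\dots,z_h\in\ker(R_\infty\to R)$ with $\phi_\infty(z_i)=(\delta_i+\delta_i^{-1}-2)^e$.
\end{enumerate}
Property~(4) holds at each finite level, since the deformation rings are topologically generated by traces of Frobenius elements. For~(5), choose an element of inertia at the $i$th place of~$Q_N$ corresponding to~$\delta_i$. Its universal trace minus two lies in $\ker(R_{Q_N}\to R)$, and it maps to $\delta_i+\delta_i^{-1}-2$ in $A_N/I_e$ by Theorem~\ref{thm:galois}(2). Lift these elements to the compact ring $R_\infty$, and take their limit.

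\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mathfrak a$ be the kernel of the augmentation $S_\infty\to\OL$. The fibre of $C_\infty$ at~$\mathfrak a$ computes the group in~\eqref{eq:seed}, which is non-zero. Since $\rhobar$ is irreducible, this group is cuspidal~\cite{Har}, and so it lies in degrees $\ell_0,\dots,2\ell_0$. Hence a minimal representative of the localization $(C_\infty)_{\mathfrak a}$ has length at most~$\ell_0$. By \cite[Lemma~6.2]{CG}, the support of $H_*(C_\infty)$ has a component of codimension at most~$\ell_0$ in $\Spec S_\infty$.

Passing to the special fibre lowers the dimension by at most one. Therefore
$$\dim A_\infty=\dim H_*(\overline C_\infty)\ge[F:\Q]+h-\ell_0=\dim R_\infty.$$
By~(3), $A_\infty$ is integral over the image of the domain~$R_\infty$. So $\phi_\infty$ is injective, and $\Spec A_\infty\to\Spec R_\infty$ is surjective.

Let $\mathfrak p$ be a prime of~$R$, and choose a prime $\mathfrak P$ of~$A_\infty$ above its preimage in~$R_\infty$. By~(5), $\mathfrak P$ contains every $\delta_i-1$. Consider the spectral sequence of $A_\infty$-modules
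$$\mathrm{Tor}_i^{\overline S_\infty}(H_j(\overline C_\infty),\overline\Lambda)\Rightarrow H_{i+j}(\overline C{}^0).$$
The annihilator of $H_*(\overline C_\infty)$ in $A_\infty$ is nilpotent, so there is a least~$j$ with $H_j(\overline C_\infty)_{\mathfrak P}\ne0$. For this~$j$, Nakayama's lemma gives
$$H_j(\overline C{}^0)_{\mathfrak P}=H_j(\overline C_\infty)_{\mathfrak P}/(\delta_1-1,\dots,\delta_h-1)\ne0.$$
By~(4), it follows that $\ker\phi\subset\mathfrak p$. Since $\mathfrak p$ was arbitrary, $\ker\phi$ is nilpotent.

Thus $\phi$ identifies $R^{\red}$ with the subring of $e$th powers in $\overline\T{}^{\red}$. Taking $e$th roots, we obtain
$$R^{\red}\simeq\overline\T{}^{\red}.$$
This sends the universal trace of $\Frob_w$ to~$T_w$, and the universal character at $v|p$ to~$\chi_{v,1}$. Finally, $\overline\T{}^{\red}=(\T/\varpi)^{\red}$, because $H_*(\overline C{}^0)$ and $H_*(C^0)/\varpi$ have the same support. The point $R\to k[[t]]$ defined by~$\rho$ factors through $R^{\red}$, so $\rho$ is modular.

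The same application of Nakayama's lemma shows that the support of $H_*(\overline C{}^0)$ is the whole locus in $\Spec A_\infty$ cut out by the $h$ elements $\delta_i-1$. Its dimension is therefore at least~$\ell_0$. \qed

\subsection{Proof of Theorem~\ref{thm:elliptic}}

Since $-d\equiv1\bmod4p$, the field $K$ is ramified only at $p$ and~$d$, and $p$ splits in $\Q(\sqrt{-d})$. The element $a$ is a $p$th power in each completion $K_v\simeq\Q_p(\zeta_p)$. So $(\ast)$ holds, and $F/K$ is ramified exactly at~$(a)$. This prime differs from its complex conjugate. Hence complex conjugation does not extend to an automorphism of~$F$, and $F$ is not CM.

Let $\Sigma$ consist of the primes dividing $pd\ell N_E$. The image of~$G_F$ is $\SL_2(\F_p)$. At $v|p$, the character on the connected part of $E[p]$ is unramified and sends $\Frob_v$ to~$a_p$, so its square is non-trivial. The primes dividing~$N_E$ are unramified in~$F$. The places above~$d$ have residue degree $2$ or~$2p$, and those above~$\ell$ have residue degree $1$ or~$p$. This verifies hypotheses (1)--(3). The newform attached to~$E$ has a base change to~$F$ by~\cite{Lan}, and its ordinary stabilization gives~(4). So Theorem~\ref{thm:main} applies.

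For the last assertion, note that $R^{\red}$ is finite over~$\overline\Lambda$. If $\rho$ extends to~$G_K$, then its characters $\chi_v$ agree at places which are conjugate over~$K$. The points with this property lie over a closed subset of $\Spec\overline\Lambda$ of dimension $[K:\Q]$. But
$$\dim R\ge p[K:\Q]/2>[K:\Q].$$
So some one-dimensional prime of~$R$ does not lie over this subset. The normalization of the corresponding quotient is a power series ring over a finite field, and it carries the required representation. \qed

\end{document}
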